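\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{hyperref}
\usepackage[margin = 1.2in]{geometry}

\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Conj}[Thm]{Conjecture}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fh}{\widehat{F}}
\newcommand{\Et}{\widetilde{E}}
\newcommand{\cP}{\mathcal{P}}

\title{Doubly Slice Fibered Knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a fibered knot is doubly slice if and only if its closed monodromy extends over $S^3$ for some embedding of the closed fiber. The criterion is the same in the smooth and locally flat categories, and it requires no ribbon hypothesis. In particular, every topologically doubly slice fibered knot is smoothly doubly slice.
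\end{abstract}

\maketitle

\section{Introduction}

McDonald \cite{mcdonald}, completing work of Donald \cite{donald} and of Issa and McCoy \cite{issamccoy}, determines which odd pretzel knots are smoothly doubly slice. This settles one case of Fox's problem \cite{fox} of describing the cross sections of the unknotted 2-sphere. Here we treat all fibered knots, in both categories.

A knot $K\subset S^3$ is smoothly (respectively, topologically) \textbf{doubly slice} if it bounds smooth (respectively, locally flat) discs in the two standard hemispheres of $S^4$ whose union is unknotted in that category. If $K$ is fibered, capping off its fiber with a disc gives a closed surface $\Sigma$. Extending the monodromy by the identity gives the \textbf{closed monodromy} $\varphi\colon\Sigma\to\Sigma$, whose mapping torus $M_\varphi$ is the $0$-surgery on $K$. The model for our result is the following theorem of Casson and Gordon.

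\begin{Thm}\cite[Theorem 5.1]{cg}
\label{cg}
A fibered knot is homotopy ribbon in some homotopy $4$-ball if and only if its closed monodromy extends over a handlebody.
\end{Thm}

Homotopy ribbon means that the knot group surjects onto the group of the disc complement. The proof of Theorem \ref{cg} depends on this, and the halves of a double slicing come with no such hypothesis. We show that they nevertheless determine a 3-dimensional structure. Say that an orientation preserving diffeomorphism $\varphi$ of $\Sigma$ \textbf{extends over $S^3$} if, for some smooth embedding $\Sigma\subset S^3$, it is the restriction of an orientation preserving diffeomorphism of $S^3$.

\begin{Thm}
\label{mainthm}
Let $\varphi$ be an orientation preserving diffeomorphism of a closed connected oriented surface of genus $g\geq2$. Then $\varphi$ extends over $S^3$ if and only if $M_\varphi$ has a locally flat embedding in $S^1\times S^3$ under which a generator of $H^1(S^1\times S^3)$ restricts to the class of the fibration.
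\end{Thm}

For knots, this gives:

\begin{Thm}
\label{knots}
For $K$ a fibered knot in $S^3$, the following are equivalent:
\begin{enumerate}
\item $K$ is topologically doubly slice,
\item $K$ is smoothly doubly slice, and
\item the closed monodromy of $K$ extends over $S^3$.
\end{enumerate}
\end{Thm}

The discs in $(2)$ lie in standard smooth $4$-balls. For general knots $(1)$ does not imply $(2)$, even among smoothly slice knots, by work of Meier \cite{meier}. For fibered knots, Theorem \ref{knots} turns every smooth obstruction into a topological one. For example, all cyclic branched covers of a topologically doubly slice fibered knot embed smoothly in $S^4$, so the lattice obstructions of \cite{donald,issamccoy} apply to it.

The implication $(3)\Rightarrow(2)$ is a short construction in the spirit of Zeeman \cite{zeeman} and of Aitchison and Silver \cite{as}. The work lies in $(1)\Rightarrow(3)$. We attach a canonical 3-manifold with boundary $\Sigma$ to each half of a double slicing, and then use unitary representations to show that the union of these two manifolds is simply connected.

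The algebraic input is Kielak's virtual fibering theorem \cite{kielak}, applied to subgroups of the nilpotent completion of a free group. The absolute statements about these subgroups in Section \ref{groups} (no mapping tori, virtually free-by-cyclic, hyperbolic, dimension two) overlap with the recent preprints \cite{pronil,parafree} on Baumslag's parafree conjecture, and we claim no novelty for them; see also \cite{fisher,fls}. We include proofs because we need relative versions. Extending representations by the theorem of Gerstenhaber and Rothaus \cite{gr} is familiar from Gordon's work on ribbon concordance \cite{gordon}. A representation that extends over both sides of a hypersurface is also the obstruction to embedding in \cite{slices}.

\section{The Main Argument}

Each half of a double slicing will be handled by the following criterion, whose proof occupies Sections \ref{groups}--\ref{finite}. Homology has integer coefficients unless others are shown.

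\begin{Thm}
\label{crit}
Let $\Sigma$ have genus $g\geq2$, let $\varphi$ fix a basepoint, and put $\pi=\pi_1\Sigma$. Let $\Gamma$ be a group, $\theta$ an automorphism of $\Gamma$, and $\iota\colon\pi\to\Gamma$ a homomorphism with $\theta\iota=\iota\varphi_*$. Suppose that $\Gamma\rtimes_\theta\Z$ is finitely generated, $H_1(\Gamma)\cong\Z^g$, $H_2(\Gamma)=0$, and $\iota$ is onto on $H_1$. Then $\Sigma$ is the boundary of a compact connected oriented $3$-manifold $N$ such that:
\begin{enumerate}
\item $\varphi$ extends to a diffeomorphism of $N$, and
\item for every $\rho\colon\pi_1N\to U(n)$ there is $\sigma\colon\Gamma\to U(n)$ with $\sigma\iota=\rho|_\pi$, which is nontrivial if $\rho$ is.
\end{enumerate}
\end{Thm}

\begin{proof}[Proof of Theorem \ref{mainthm}]
If $\varphi$ extends over $S^3$, then the mapping torus of the extension contains $M_\varphi$, and it is $S^1\times S^3$ by Cerf's theorem \cite{cerf}.

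Conversely, suppose that $M_\varphi$ is embedded as in the statement. Its Poincar\'e dual restricts to zero on $M_\varphi$, so it is zero, and $M_\varphi$ separates. In the universal cover we obtain
\[
\R\times S^3=W_1\cup_{\R\times\Sigma}W_2
\]
with each $W_i$ connected. The Mayer--Vietoris map $H_3(\R\times S^3)\to H_2(\R\times\Sigma)$ is dual to restriction on $H^1_c$. It is an isomorphism, as both groups $H^1_c$ are pulled back from $\R$. Hence $H_2(W_i)=0$ and $H_1(\Sigma)=H_1(W_1)\oplus H_1(W_2)$. Cup products of classes from $H^1(W_i)$ vanish on $[\Sigma]$, so each summand has rank at most $g$, and therefore exactly $g$.

Put $\Gamma_i=\pi_1W_i$. The group $\Gamma_i\rtimes\Z$ is the fundamental group of a compact manifold, so Theorem \ref{crit} applies and gives $N_1$ and $N_2$. Then $\varphi$ extends over $Y=N_1\cup_\Sigma-N_2$.

Suppose that $\pi_1Y\neq1$. By geometrization it is residually finite \cite{hempelrf}, so it has a nontrivial representation in some $U(n)$. Restrict this to the $N_i$ and apply part $(2)$ of Theorem \ref{crit}. We obtain representations of $\Gamma_1$ and $\Gamma_2$ that agree on $\pi$ and are not both trivial. This contradicts van Kampen's theorem for $\R\times S^3$. So $Y$ is simply connected, and $Y\cong S^3$ by the Poincar\'e conjecture.
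\end{proof}

\begin{proof}[Proof of Theorem \ref{knots}]
Clearly $(2)$ implies $(1)$. Assume $(1)$. The unknot satisfies $(3)$, and the trefoils and the figure eight knot are not topologically slice, so we may take $g\geq2$. Surgery on the unknotted sphere turns $S^4$ into $S^1\times S^3$ and the equator into the $0$-surgery on $K$; we use \cite{fq} for normal bundles. A meridian of $K$ generates $\pi_1(S^1\times S^3)$, so Theorem \ref{mainthm} gives $(3)$.

Assume $(3)$. After an isotopy, the extension is $\varphi\times\mathrm{id}$ on a collar of $\Sigma$. It is then the identity on a ball obtained by thickening the capping disc. Consider the open book whose page is the complementary $3$-ball, with the extension as its monodromy. By Cerf's theorem it is the standard $S^4$, and its binding $S$ is unknotted. It contains the open book of $K$, which is a smooth $3$-sphere meeting $S$ transversely in $K$.

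It remains to make the two sides $Z_1,Z_2$ of this $3$-sphere standard. Put $\widehat Z_i=Z_i\cup B^4$, so that $\widehat Z_1\#\widehat Z_2\cong S^4$. Take the connected sum of $Z_1$ with $\widehat Z_2$, and of $Z_2$ with $\widehat Z_1$, at interior points away from $S$. Both sides become standard balls. The exterior of $S$ has been summed with $S^4$, so $S$ is still unknotted. This proves $(2)$.
\end{proof}

\section{Subgroups of the Nilpotent Completion}
\label{groups}

Let $F$ be a free group of rank $g\geq2$ with lower central series $\gamma_cF$. We regard $\Fh=\varprojlim F/\gamma_cF$ as a subgroup of the pro-$2$ completion $\Pi$ of $F$. Closed subgroups of $\Pi$ are free pro-$2$ groups. Consequently, abelian subgroups of $\Fh$ are cyclic: the closure of one is procyclic, so it embeds in some $(\gamma_cF/\gamma_{c+1}F)\otimes\Z_2$, and a $\Z_2$-line meets the lattice $\gamma_cF/\gamma_{c+1}F$ in a cyclic group.

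Let $\Pi_j$ be the Frattini series of $\Pi$, and for $E\leq\Fh$ put $E_j=E\cap\Pi_j$. The map $E_j\to\Pi_j/\Pi_{j+1}$ factors through the torsion free group $\Pi_j^{ab}$. Thus $(E_j)$ is a RFRS chain in the sense of Agol \cite{agol}. If $F\leq E$, then $FE_j=E$.

Let $D\supset\Q\Fh$ be the Linnell division ring, and $D_E$ the division subring generated by $E$. Let $D_c$ be the Ore division ring of fractions of $\Z[F/\gamma_cF]$. We use the following facts, with $E$ finitely generated in the last three.
\begin{enumerate}
\item[(D1)] Automorphisms of $E$ extend to $D_E$. If $A\leq E$, then elements in distinct cosets $Ax$ are left independent over $D_A$. They span $D_E$ if $A$ is normal of finite index. If $E=A\rtimes\langle s\rangle$, then $D_E$ is the division ring of fractions of the skew Laurent ring $D_A[s^{\pm1}]$. See \cite[Section 3]{os}. In the last case $D\otimes_EV=0$ for every $\Z E$-module $V$ that is finitely generated over $\Z A$.
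\item[(D2)] The rank over $D$ of a matrix over $\Z E$ is the limit of its normalized rational ranks along any residual chain of finite quotients \cite{luck}. It equals the rank over $D_c$ for all large $c$ \cite{schick}.
\item[(D3)] If the rows of a matrix over $\Z E$ are independent after augmentation to $\F_2$, then they are independent over each local ring $\F_2[E/E_j]$. By (D2) they are independent over $D$.
\item[(D4)] If a square matrix over $\Z E$ is invertible over $D$, then there are $j$ and a nonempty open cone $\mathcal U=-\mathcal U\subset H^1(E_j;\R)$ such that the matrix, regarded over $\Q E_j$, is invertible over the Novikov ring of every $\psi\in\mathcal U$. This is \cite[Theorem 5.2]{kielak}, whose proof produces a term of the given RFRS chain; see also \cite{os}.
\end{enumerate}
Here the Novikov ring consists of the series with finitely many terms below each level of $\psi$.

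Write $I_E$ for the augmentation ideal. Put $\Omega(E)=D\otimes_EI_E$ and $b(E)=\dim_D\Omega(E)$. The map $\partial x=1\otimes(x-1)$ is a cocycle, meaning that $\partial(xy)=\partial x+x\partial y$. For $E'\leq E$ put
\[
C(E,E')=\ker(\Z[E/E']\to\Z)=I_E/\Z E\cdot I_{E'}.
\]
This module is generated by the values of the cocycle $x\mapsto xE'-E'$, whose kernel is $E'$. Hence $\Q\otimes C(E,E')$ is finitely generated exactly when $E$ is finitely generated over $E'$, that is, generated by $E'$ and a finite set. If $E=E'*U$ with $U$ free, then a basis of $U$ gives a $\Z E$-basis of $C(E,E')$.

Part $(1)$ of the next lemma is the freeness argument of Peterson and Thom \cite{pt}.

\begin{Lem}
\label{basic}
\begin{enumerate}
\item Let $E=\langle G,z_i\rangle\leq\Fh$, and let $\partial$ be a cocycle from $E$ to a left $D_E$-vector space. If the $\partial z_i$ are independent modulo the span of $\partial G$, then $E$ is the free product of $G$ and the free group on the $z_i$.
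\item If $E\leq\Fh$ is finitely generated and $x_1,\dots,x_r\in E$ form a free pro-$2$ basis of its closure, then the $\partial x_i$ are independent in $\Omega(E)$.
\item $\Fh$ has no subgroup $G\rtimes\Z$ with $G$ nontrivial and finitely generated.
\end{enumerate}
\end{Lem}

\begin{proof}
$(1)$ The kernel of the map from the free product to $E$ acts freely on the Bass--Serre tree. So it is free, and its abelianization embeds in $\bigoplus_i\Z E$ by the Fox derivatives with respect to the $z_i$. Applying $\partial$ shows that these derivatives vanish on the kernel, which is therefore trivial.

$(2)$ Let $E'$ be the intersection of $E$ with an open normal subgroup of its closure. Then $E'\cap\langle x_i\rangle\to E'$ is injective on rational $H_1$, as one sees by mapping on to the abelianization of that open subgroup. So the $x_i-1$ are independent in $\Q[E/E']\otimes_EI_E$. Thus adjoining their rows to any finite matrix of relations for $I_E$ raises its normalized rank by $r$. Now apply (D2).

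$(3)$ If $E=G\rtimes\langle s\rangle$, then $C(E,\langle s\rangle)$ is finitely generated over $\Z G$, so $b(E)\leq1$ by (D1). By $(2)$, $E$ is abelian. It is then cyclic, a contradiction.
\end{proof}

For the rest of this section, $E$ is finitely generated and $F\leq E\leq\Fh$. By Lemma \ref{basic}, a basis of $F$ extends to a finite subset of $E$ that $\partial$ takes to a basis of $\Omega(E)$, and this subset freely generates a subgroup $\Phi$. We call $\Phi$ a \textbf{frame} of $E$.

A \textbf{splitting} of $E$ is a homomorphism $\psi\colon\Et=E_j\to\Z$ with $\psi(F\cap\Et)=\Z$ whose kernel $A$ is finitely generated over $A\cap\Phi$ for some frame $\Phi$. Then $E=AF$. So whenever $F\leq E'\leq E$, the restriction of $C(E,E')$ to $A$ is $C(A,A\cap E')$.

We will also use a second subgroup $F_-$ generated by $g$ elements that map to a basis of $F/\gamma_2F$. These elements form a free pro-$2$ basis of $\Pi$, and everything in this section applies equally with $F_-$ in place of $F$.

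\begin{Lem}
\label{exist}
Let $V$ be a finitely generated $\Z E$-module with $D\otimes_EV=0$. Then $E$ has a splitting for which $\Q\otimes V$ is finitely generated over $\Q A$. If $F_-\leq E$, we can also arrange that $\psi(F_-\cap\Et)=\Z$.
\end{Lem}

\begin{proof}
Choose a frame $\Phi$ and add $C(E,\Phi)$ to $V$ as a summand. There is a square matrix of relations among generators of $V$ that is invertible over $D$. Take $\Et=E_j$ and $\mathcal U$ from (D4).

We first choose $\psi$. Consider the restriction maps from $H^1(\Et)$ to $H^1(F\cap\Et)$ and to $H^1(F_-\cap\Et)$. The coordinates of $\Fh\to\Z^g$ show that each has rank at least two and is nonzero modulo every odd prime. Each is nonzero modulo $2$ as well, because $F\cap\Et$ and $F_-\cap\Et$ surject onto $\Pi_j/\Pi_{j+1}$, whose characters lift to integral classes on $\Et$. So modulo each prime, the classes with a vanishing restriction lie in two proper subspaces. For almost all primes these have codimension at least two. By the usual sieve, a positive proportion of the integral classes in $\mathcal U$ have both restrictions primitive. Let $\psi$ be one of them, and take $s$ with $\psi(s)=1$.

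Let $e$ be the column of generators of $\Q\otimes V$ over $\Q\Et$. Truncating the two Novikov inverses gives $e=M_+e=M_-e$, where $M_\pm$ are matrices over $\Q\Et$ supported in $1\leq\pm\psi\leq L$ for some $L$. By induction, the entries of $s^le$ with $|l|\leq L$ generate $\Q\otimes V$ over $\Q A$.
\end{proof}

Given a splitting, choose a basis $s,x_1,\dots,x_n$ of $\Phi\cap\Et$ with $s\in F$, $\psi(s)=1$ and $\psi(x_i)=0$. Let $\mathbf a$ be a finite set generating $A$ over $A\cap\Phi$. Put $x_{i,l}=s^lx_is^{-l}$ and $A_L=\langle\mathbf a,\ x_{i,l}:|l|\leq L\rangle$.

\begin{Prop}
\label{split}
Every splitting has the following properties.
\begin{enumerate}
\item $A$ is free. For all large $L$, it is the free product of $A_L$ and the free group on the $x_{i,l}$ with $|l|>L$.
\item Let $k$ be a field and $V$ a $k\Et$-module whose restriction to $A$ is induced from a finitely generated subgroup. (This holds if $V$ is finitely presented over $kA$.) Then $V$ is projective over $kA$, and the kernel of any cocycle $A_L\to V$ is a free factor of $A_L$.
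\end{enumerate}
Moreover, $E$ has a finite classifying space, $\operatorname{cd}E\leq2$, and $\chi(E)=1-b(E)$.
\end{Prop}

\begin{proof}
$(1)$ By Shapiro's lemma and (D1), $\partial s,\partial x_1,\dots,\partial x_n$ are independent in $\Omega(\Et)$. Modulo $D\partial s$ we have $\partial x_{i,l}=s^l\partial x_i$, and these vectors are independent over $D_A$. The $D_A$-span of $\partial\mathbf a$ is finite dimensional, so its intersection with their span involves only finitely many $l$. Lemma \ref{basic}$(1)$ now gives the free product decomposition.

By Grushko's theorem for $A_L$, the group $A$ is a free product of a free group and finitely many finitely generated, noncyclic, freely indecomposable groups. Conjugation by $s$ permutes the conjugacy classes of the latter. By Lemma \ref{basic}$(3)$ there are none, so $A$ is free.

$(2)$ Let $U\leq A$ be finitely generated. We claim that
\begin{equation}
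\label{free}
A\text{ acts freely on }\prod_{l=0}^mA/s^lUs^{-l}\text{ for some }m.
\end{equation}
We may enlarge $U$ to a finitely generated free factor. By the Kurosh theorem, the nontrivial stabilizers are then free factors of $A$, and for each $m$ they fall into finitely many conjugacy classes. If the claim fails, their maximal rank is eventually a constant $r\geq1$. Let $\mathcal S_m$ be the set of classes of rank $r$. Forgetting the last or the first coordinate gives $\mathcal S_{m+1}\subset\mathcal S_m\cap s\mathcal S_ms^{-1}$ for large $m$. So $\mathcal S_m$ is eventually constant and permuted by $s$, contradicting Lemma \ref{basic}$(3)$.

If $V$ is induced from $U$, then it is also induced from each $s^lUs^{-l}$. It is therefore a summand of each $k[A/s^lUs^{-l}]\otimes_kV$, with the diagonal action. Iterating and using \eqref{free}, we see that $V$ is a summand of a free $kA$-module.

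Now let $G\neq1$ be the kernel of a cocycle $A_L\to V$, and let $G'$ be the smallest free factor of $A_L$ containing $G$. If $G'\neq G$, projectivity gives a nonzero cocycle $G'\to kG'$ vanishing on $G$. Its coefficient at the identity is a nonconstant almost invariant function on $G'$ that is invariant under the infinite subgroup $G$. By the relative form of Stallings' ends theorem \cite{swarup,dd}, $G$ lies in a proper free factor of $G'$. This is a contradiction, so $G=G'$.

For the last statement, take $L$ large. By $(1)$, $\Et$ is an HNN extension of $A_L*\langle x_{1,L+1},\dots,x_{n,L+1}\rangle$ with stable letter $s$, which conjugates the free factor $A_L$ to the free factor $\langle\mathbf a,\ x_{i,l}:1-L\leq l\leq L+1\rangle$. So $\operatorname{cd}\Et\leq2$ and $\chi(\Et)=-n=\chi(\Phi\cap\Et)$. Free factors are malnormal, so a path in the Bass--Serre tree with nontrivial stabilizer is monotone in height. By \eqref{free} it has bounded length. The combination theorem \cite{bf} shows that $\Et$, and hence $E$, is hyperbolic. As $E$ is torsion free, it has a finite classifying space. Finally $\operatorname{cd}E=\operatorname{cd}\Et$ and $\chi(E)=\chi(\Phi)=1-b(E)$.
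\end{proof}

Let $F\leq E'\leq E$, with $E'$ finitely generated. We call $E'$ \textbf{independent} in $E$ if $\Omega(E')\to\Omega(E)$ is injective. Its \textbf{saturation} is the subgroup of those $x\in E$ for which $\partial x$ lies in the image of this map. Part $(2)$ below is an analogue of a theorem of Jaikin-Zapirain for free groups \cite{jaikin}.

\begin{Prop}
\label{factor}
\begin{enumerate}
\item If $E'$ is independent in $E$, then $E$ has a splitting for which $A\cap E'$ is a free factor of $A$. It has finite corank if $b(E')=b(E)$. One splitting can be chosen to serve for finitely many $E'$. Moreover, $C(E,E')$ has projective dimension at most one, so $H_2(E';k)\to H_2(E;k)$ is injective for all coefficients $k$.
\item The saturation of any $E'$ is finitely generated and independent in $E$.
\end{enumerate}
\end{Prop}

\begin{proof}
$(1)$ Extend a frame $\Phi'$ of $E'$ to a frame $\Phi$ of $E$. Apply Lemma \ref{exist} to $C(E,\Phi)\oplus(\Z E\otimes_{E'}C(E',\Phi'))$, or to a sum of such modules if there are several $E'$. Then $A'=A\cap E'$ is generated over $A\cap\Phi'$ by a finite set $\mathbf a'$. Take $\mathbf a\supset\mathbf a'$, and choose the basis so that $s,x_1,\dots,x_{n'}$ is a basis of $\Phi'\cap\Et$. For large $L$,
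\[
A'=U*\langle x_{i,l}:i\leq n',\ |l|>L\rangle,\qquad U=\langle\mathbf a',\ x_{i,l}:i\leq n',\ |l|\leq L\rangle.
\]
Thus $\Q\otimes C(A,A')$ is the sum of a free module and a module induced from $A_L$. Its canonical cocycle has kernel $U$ on $A_L$. By Proposition \ref{split}, $U$ is a free factor of $A_L$, so $A'$ is a free factor of $A$. The corank is finite when $\Phi'=\Phi$.

It follows that $C(E,E')$ is free over $\Z A$, so it has projective dimension at most one over $\Z\Et$. Its projective dimension over $\Z E$ is finite, since it is $\Z$-free and $\operatorname{cd}E<\infty$. The two dimensions are therefore equal.

$(2)$ Extend a basis of $F$ by elements of $E'$ to a set that $\partial$ takes to a basis of the image of $\Omega(E')$. This set generates an independent free subgroup $\Phi'$. By $(1)$, there is a splitting with $A=B*U$, where $B=A\cap\Phi'$. Let $E''$ be the saturation, and put $A''=A\cap E''$.

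The space $D_A\otimes_AC(A,B)$ is a finitely generated $D_A[s^{\pm1}]$-module, and $A''$ consists of the elements of $A$ whose classes in it are torsion. The torsion submodule is finite dimensional over $D_A$, so it involves only finitely many basis elements of $U$. Hence $A''\leq B*U_0$ for a finitely generated free factor $U_0$ of $U$. Intersections of two free factors are free factors, so there is a smallest free factor $A^+$ of $A$ containing $A''$. It is finitely generated over $B$ and normalized by $s$. The classes of its elements thus span a finite dimensional submodule, which must be torsion. So $A^+=A''$.

Therefore $E''=A''F$ is finitely generated, and $D\otimes C(E'',\Phi')=0$ by (D1). So $\Phi'$ is a frame of $E''$, and $E''$ is independent.
\end{proof}

\section{The Canonical Filling}
\label{filling}

We now adopt the hypotheses of Theorem \ref{crit}. Since $H_2(\Gamma)=0$, the kernel of $H_1(\Sigma)\to H_1(\Gamma)$ is a Lagrangian summand. Choose a handlebody bounded by $\Sigma$ that kills this summand, and write it as the product of a planar surface and an interval. This divides $\Sigma$ into two connected planar surfaces $R_+$ and $R_-$, separated by $g+1$ annuli, with $H_1(R_\pm)\cong H_1(\Gamma)$.

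Put $F=\pi_1R_+$. By Stallings' theorem \cite{stallings}, $F/\gamma_cF\cong\Gamma/\gamma_c\Gamma$ for all $c$. This gives a homomorphism $\Gamma\to\Fh$, and $\theta$ induces an automorphism of $\Fh$. Let $F_+=F$, $F_-$, $H$ and $\Lambda$ be the images in $\Fh$ of $\pi_1R_+$, $\pi_1R_-$, $\pi$ and $\Gamma$. The surfaces $R_\pm$ are $\pi_1$-injective in $\Fh$, and $\theta$ preserves $H$ and $\Lambda$.

Let $\cP$ be the set of finitely generated groups $H\leq E\leq\Fh$ with $\dim H_1(E;\F_2)=g$, or equivalently with $H_1(F_\pm;\F_2)\to H_1(E;\F_2)$ onto. It is preserved by $\theta$, and the group generated by two members is a member. For $E\in\cP$, the module $C(E,F_\pm)$ has a square matrix of relations that is invertible after augmentation to $\F_2$. By (D3),
\begin{equation}
\label{acyclic}
D\otimes_EC(E,F_\pm)=0\qquad\text{and}\qquad\F_2\otimes_{E_j}C(E,F_\pm)=0\text{ for all }j.
\end{equation}
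So $F_\pm$ are frames of $E$, and every inclusion between members of $\cP$ is independent. Also $\chi(E)=1-g$, which gives $H_2(E;\F_2)=0$. As $H_2(E)$ is free abelian, it vanishes too.

We will see in Section \ref{finite} that $\cP$ is nonempty.

\begin{Prop}
\label{least}
If $\cP$ is nonempty, then it has a least element $E_*$. There is a compact oriented irreducible $3$-manifold $N$ with $\partial N=\Sigma$ and an isomorphism $\pi_1N\cong E_*$ compatible with the maps from $\pi$.
\end{Prop}

\begin{proof}
For $E\in\cP$, let $X$ be a finite classifying space containing $\Sigma$ as a subcomplex, so that the inclusion induces $\pi\to E$. Since $H_2(E)=0$, there is $z\in H_3(X,\Sigma)$ with $\partial z=[\Sigma]$.

\smallskip
\emph{Step 1: for some $E\in\cP$, the pair $(X,\Sigma)$ is a Poincar\'e pair.}
Fix $E^0\in\cP$. By Lemma \ref{exist} and Proposition \ref{factor}, it has a splitting $\psi$, for both $F_+$ and $F_-$, whose kernel $A^0$ contains $B_\pm=A^0\cap F_\pm$ as free factors of finite corank. Consider the members $E\leq E^0$ of $\cP$ for which $A=A^0\cap E$ is a free factor of $A^0$. For each of them, $B_\pm$ is a free factor of $A$ of some finite corank $m_\pm$, and $\psi$ restricts to a splitting. Choose $E$ with $m_+$ minimal.

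Put $C_\pm=C(E,F_\pm)$. This is free of rank $m_\pm$ over $\Z A$, so it has a resolution
\begin{equation}
\label{resolution}
0\to\Z\Et^{m_\pm}\xrightarrow{\ s-W_\pm\ }\Z\Et^{m_\pm}\to C_\pm\to0,\qquad W_\pm\in GL_{m_\pm}(\Z A).
\end{equation}
With coefficients in $\Z E$, the homology of $(X,R_\pm)$ is $C_\pm$, concentrated in degree one. Dualizing \eqref{resolution} and using Shapiro's lemma, we see that its cohomology is concentrated in degree two, where it is $\Z A$-free of rank $m_\pm$. Consider the cap products with $z$,
\[
\mu_\pm\colon H^2(X,R_\pm;\Z E)\to H_1(X,R_\mp;\Z E)=C_\mp.
\]

Suppose that $\mu_+$ is not onto; the case of $\mu_-$ is the same. Its cokernel is finitely presented over $\Z A$, and $V=k\otimes\operatorname{coker}\mu_+$ is nonzero for some prime field $k$. Let $c\colon E\to C_-\to V$ be the canonical cocycle. The image of $\mu_+$ contains that of $H_1(\Sigma,R_-;\Z E)$. Indeed, duality on $\Sigma$ identifies this group with $H^1(R_+;\Z E)$, which maps to $H^2(X,R_+;\Z E)$ compatibly with cap products. Hence $c$ vanishes on $H$. It does not vanish on $A$, since $c(A)$ generates $V$.

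Put $E'=\ker c$ and $A'=A\cap E'$, and use Proposition \ref{split} with the frame $F$. Each $A'\cap A_L$ is a free factor of $A_L$. Its corank is nonincreasing for large $L$, because $A'$ contains all the $x_{i,l}$. Once the corank is constant,
\[
A'=(A'\cap A_L)*\langle x_{i,l}:|l|>L\rangle.
\]
So $A'$ is a proper free factor of $A$, and $E'=A'F$ is finitely generated. By \eqref{acyclic}, $s-1$ is invertible on the finite dimensional space $H_1(A,B_+;\F_2)$. It is then invertible on the invariant subspace $H_1(A',B_+;\F_2)$, so $\F_2\otimes_{E'}C(E',F)=0$. Thus $E'\in\cP$, contradicting minimality.

So both $\mu_\pm$ are onto. As $\Z A$ lies in a division ring, $m_+=m_-$ and both maps are isomorphisms. By the five lemma, $(X,\Sigma)$ is a Poincar\'e pair.

\smallskip
\emph{Step 2: a reflected union of four copies of $X$ is homotopy equivalent to a closed $3$-manifold.}
Let $Y_1$ be the double of $X$ along $R_+\sqcup R_-$. It is a Poincar\'e pair \cite{wall} whose boundary $T$ consists of the tori obtained by doubling the annuli. These tori are $\pi_1$-injective. Indeed, the core of an annulus has infinite order in $E$, and a transverse loop on the torus crosses $R_-$ once. Let $Y_2$ be the double of $Y_1$ along $T$. It is an aspherical oriented Poincar\'e complex.

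Let $\widetilde X$ be the cover with group $\Et$. The preimages $\widetilde R_\pm$ are connected. Pull this cover back to $\widetilde Y_1$ and $\widetilde Y_2$ by the folding maps. Then $\widetilde Y_1$ is obtained from $Y_0=\widetilde X\cup_{\widetilde R_+}\widetilde X$ by identifying the two copies of $\widetilde R_-$. Let $u$ be the resulting stable letter. Extend $\psi$ to $\pi_1Y_0$ by folding, and to $\pi_1\widetilde Y_1$ by taking $\psi(u)$ large.

We compute over the integral Novikov ring of $\psi$ or $-\psi$. The matrices in \eqref{resolution} are invertible there, so both inclusions $\widetilde R_-\to Y_0$ are Novikov homology equivalences. The Novikov homology of $\widetilde R_-$ is free of finite rank and concentrated in degree one. Hence the Mayer--Vietoris map for $\widetilde Y_1$ has the form $\Theta-u\Theta'$, where $\Theta,\Theta'$ are invertible matrices over the Novikov ring of $\pi_1Y_0$ that do not depend on $\psi(u)$. For large $\psi(u)$, a geometric series inverts this map for both $\psi$ and $-\psi$. Also $\psi$ is then nonzero on every boundary torus. So $\widetilde Y_1$ and its boundary are Novikov acyclic. After we extend $\psi$ by folding, the same holds for $\widetilde Y_2$.

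By Sikorav's theorem \cite{sikorav}, the kernel of $\psi$ on the $PD_3$ group $\pi_1\widetilde Y_2$ is finitely generated. It is therefore a $PD_2$ group \cite{hk}, and so a closed surface group \cite{el}. Thus $\pi_1\widetilde Y_2$ is the group of a surface bundle over the circle. A torsion free finite extension of the group of a closed Haken manifold is the group of a closed aspherical $3$-manifold \cite{zimmermann}. We obtain such a manifold $Y$ and a homotopy equivalence $h\colon Y\to Y_2$.

\smallskip
\emph{Step 3: cutting out $N$.}
Homotope $h$ so that $h^{-1}(T)$ is incompressible and has as few components as possible. These components are tori, and we may assume that $h$ is a covering on each. Let $P$ be a piece of $Y$ cut along them. Lift $h|_P$ to the cover $(Y_1',T')$ of $(Y_1,T)$ with fundamental group $\pi_1P$.

Suppose two components of $\partial P$ mapped to the same component of $T'$. They would have homotopic finite covers in $P$, so $P$ would be $T^2\times I$. Then $Y_1'$ would deformation retract to that component, and a homotopy of $h$ would remove both tori. So distinct components of $\partial P$ map to distinct components of $T'$, and $[P,\partial P]$ has nonzero image in $H_3(Y_1',T')$. By duality the cover is finite. Hence $P\to Y_1$ has nonzero degree, of the same sign as its degree on each boundary torus. Adjacent pieces therefore have degrees of the same sign. Since $h$ has degree one, there is just one piece $P$ over each copy of $Y_1$. The map $P\to Y_1$ is a homotopy equivalence, and it is a homeomorphism on the boundary.

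Next homotope this map relative to $\partial P$ so that the preimage of $R_+\sqcup R_-$ is incompressible. It has no closed component, as $F_\pm$ is free. Any other component maps injectively on its boundary. It therefore has degree $\pm1$ onto $R_+$ or $R_-$, and contains the entire preimage of the boundary of that surface. So there is one component over each of $R_\pm$, and we may take $h$ to be a homeomorphism on it. The preimage $N$ of one copy of $X$ is irreducible and has boundary $\Sigma$. The map $N\to X$ is $\pi_1$-injective and has degree one, so it is an isomorphism on $\pi_1$.

\smallskip
\emph{Step 4: $E$ is the least element.}
Let $E'\in\cP$ and put $G=\langle E,E'\rangle\in\cP$. Choose a splitting of $G$ whose kernel meets both $E$ and $E'$ in free factors. It then meets $E\cap E'$ in a free factor. As in Proposition \ref{factor}, $H_2(E\cap E')$ injects into $H_2(G)=0$. Thus the cover of $N$ with group $E\cap E'$ has a null-homologous copy of $\Sigma$ in its boundary. It must be compact with no other boundary, so it has degree one. Hence $E\leq E'$.
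\end{proof}

\section{Extending Representations}

The theorem of Gerstenhaber and Rothaus \cite{gr} states that the map $U(n)^m\to U(n)^m$ given by $m$ words with constant coefficients has degree $d^n$, where $d$ is the determinant of the matrix of exponent sums. It applies directly only to a finite index subgroup of a member of $\cP$. A parity argument brings the conclusion back to the whole group.

\begin{Prop}
\label{extend}
If $E'\leq E$ are members of $\cP$, then every representation $\rho\colon E'\to U(n)$ extends to $E$.
\end{Prop}

\begin{proof}
By Proposition \ref{factor}, there is a splitting with $A=A'*\langle a_1,\dots,a_m\rangle$, where $A'=A\cap E'$. For $\Et\leq G\leq E$, put $G'=G\cap E'$, and let $Z(G)$ be the space of extensions of $\rho|_{G'}$ to $G$.

A \textbf{model} for $G$ consists of elements $y_1,\dots,y_q$ generating $G$ over $G'$, together with elements $r_1,\dots,r_q$ of
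\[
Q=\ker\bigl(G'*F(y_1,\dots,y_q)\to G\bigr)
\]
that form a $\Z G$-basis of $Q^{ab}$. Evaluating the $r_i$, with $\rho$ on $G'$, gives a map $f\colon U(n)^q\to U(n)^q$. The space $Z(G)$ is a compact subset of $f^{-1}(1)$.

It is also open in $f^{-1}(1)$. To see this, choose a finite set normally generating $Q$, which exists because $G$ is finitely presented. Let $\varepsilon$ be the function on $U(n)^q$ measuring the largest distance of an element of this set from $1$. Each such element is a product of conjugates of the $r_i^{\pm1}$ and commutators in $Q$. So $\varepsilon\leq\mathrm{const}\cdot(|f-1|+\varepsilon^2)$, and $\varepsilon=O(|f-1|)$ near $Z(G)$. We may therefore define $d(G)\in\Z/2$ as the local degree of $f$ along $Z(G)$. If $d(G)\neq0$, then $Z(G)$ is nonempty.

The number $d(G)$ does not depend on the model. Adding a generator together with a relator defining it does not change the degree, so it suffices to compare two bases of the same $Q^{ab}$. The corresponding maps satisfy
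\[
\log f'=\Psi\log f+O(|\log f|^2)
\]
near $Z(G)$. On $Z(G)$, the matrix valued function $\Psi$ is the change of basis matrix evaluated in the adjoint representation, so it is invertible. The two local degrees thus agree modulo $2$.

The group $E$ has a model. Indeed, Fox calculus gives an exact sequence
\[
0\to Q^{ab}\to\Z E^q\to C(E,E')\to0.
\]
The module $C(E,E')$ has projective dimension at most one. It also has a finite free resolution, since $E$ and $E'$ have finite classifying spaces. So $Q^{ab}$ is stably free, and it becomes free after we add trivial generators. Its rank is $q$ because $\chi(E)=\chi(E')$.

For $\Et$ there is an explicit model. Write $sa_is^{-1}=w_i\in A'*\langle a_1,\dots,a_m\rangle$. The relators $sa_is^{-1}w_i^{-1}$ present $\Et$ over $\Et\cap E'$. Their exponent sum matrix represents $s-1$ on $H_1(A,A')$ up to sign, and it has odd determinant by \eqref{acyclic}. By (D3) they form a basis of $Q^{ab}$. Here $Z(\Et)=f^{-1}(1)$, so $d(\Et)=1$ by \cite{gr}.

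Since $E/\Et$ is a $2$-group, it remains to show that if $G$ has a model and $G_1\geq\Et$ has index two in $G$, then $G_1$ has a model and $d(G_1)=d(G)$. Choose $h\in G'\setminus G_1$. Multiplying by $h$ where necessary, we may assume that each $y_i$ lies in $G_1$. The generators $y_i,hy_ih^{-1}$ and relators $r_i,hr_ih^{-1}$ then form a model for $G_1$ with the same $Q$. Use coordinates $(v,w)$ in which $y_i\mapsto v_i$ and $hy_ih^{-1}\mapsto\rho(h)w_i\rho(h)^{-1}$. After we conjugate the second half of the target by $\rho(h)^{-1}$, the map of this model takes the form
\[
(v,w)\mapsto\bigl(f_1(v,w),f_1(w,v)\bigr),\qquad\text{with }f_1(v,v)=f(v).
\]
The set $Z(G_1)$ is symmetric and meets the diagonal in $Z(G)$. Perturb $f_1$ so that $1$ is a regular value of both maps near these sets. The solutions off the diagonal come in pairs, so $d(G_1)=d(G)$. Hence $d(E)=1$.
\end{proof}

\section{Exhausting the Infinite Cyclic Cover}
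\label{finite}

The group $\Lambda$ need not be finitely generated, and we do not know that it is a union of members of $\cP$. The following weaker statement is enough. This is where we use that $\Gamma\rtimes\Z$ is finitely generated.

\begin{Prop}
\label{exhaust}
$\Lambda$ is an increasing union of finitely generated subgroups $E^m\geq H$ such that $H_2(E^m;\F_p)=0$ for every prime $p$, and $\partial H$ spans a $g$-dimensional subspace of $\Omega(E^m)$.
\end{Prop}

\begin{proof}
The group $\Lambda$ is generated by the $\theta$-orbit of a finite set $S$. So $C=C(\Lambda,H)$ is finitely generated over the skew Laurent ring $\Z\Lambda[t^{\pm1}]$, where $t$ acts by $\theta$. As $H_1(H)\to H_1(\Lambda)=\Z^g$ is onto, we have $C=I_\Lambda C$. Thus the generators of $C$ satisfy a square matrix of relations $1-M$, with the entries of $M$ in $I_\Lambda[t^{\pm1}]$. By (D3), any finitely many $t$-translates of its rows are independent over $D_\Lambda$. So $D_\Lambda\otimes C$ is a finitely generated torsion $D_\Lambda[t^{\pm1}]$-module. It follows that $\Omega(\Lambda)$ is finite dimensional.

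Choose a finitely generated $\Lambda_0\leq\Lambda$ containing $H$ and $S$ such that $\partial\Lambda_0$ spans $\Omega(\Lambda)$. Among the finitely generated subgroups of $\Lambda$ containing $\Lambda_0$ and $\theta^{-1}\Lambda_0$, choose $E$ with $b=b(E)$ minimal. By Proposition \ref{factor}$(2)$, $E$ is independent in every larger finitely generated subgroup of $\Lambda$. So $\Omega(E)\cong\Omega(\Lambda)\cong\Omega(\theta E)$, and $E$ and $\theta E$ have a common frame $\Phi\leq\Lambda_0$. Put
\[
E^m=\langle\theta^lE:|l|\leq m\rangle.
\]

Let $\mathbb D$ be either $D$ or $D_c$. By (D2), for large $c$ the set $\partial\Phi$ spans both $\mathbb D\otimes I_E$ and $\mathbb D\otimes I_{\theta E}$. So $\partial E$ and $\partial(\theta E)$ have the same span in any group containing both. Since $\theta$ acts on $\mathbb D$, the same is true of $\partial(\theta^lE)$ and $\partial(\theta^{l+1}E)$. Hence $\partial\Phi$ spans $\mathbb D\otimes I_{E^m}$ for every $m$.

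Taking $\mathbb D=D$, we see that $b(E^m)=b$. So each $E^m$ is also independent in all larger finitely generated subgroups of $\Lambda$. Taking $\mathbb D=D_c$, we have
\[
1-b=\chi(E^m)=1-\dim(D_c\otimes I_{E^m})+\dim H_2(E^m;D_c).
\]
Therefore $H_2(E^m;D_c)=0$, and the basis of $\Phi$ gives a basis of $D_c\otimes I_{E^m}$. Both statements pass to the union $\Lambda$.

Fix a prime $p$, put $P=F/\gamma_cF$, and filter $\Z P$ by the powers of $(p,I_P)$. The graded ring of $\Z P$ for the powers of $I_P$ is the enveloping ring of the free nilpotent Lie ring $\mathfrak l$ of $P$. This is Quillen's theorem \cite{quillen} over $\Q$, and it holds over $\Z$ because that enveloping ring is torsion free. So the graded ring of our filtration is a polynomial ring in one variable over the enveloping algebra of $\mathfrak l\otimes\F_p$, which is a domain. The filtration is separated, as $P$ is residually a finite $p$-group. It therefore defines a $\theta$-invariant discrete valuation on $D_c$. Let $O$ be the valuation ring, $\varpi$ a uniformizer, and $\kappa$ the residue division ring. Then $\kappa$ has characteristic $p$, and every element of $\Lambda$ maps to $1\in\kappa$.

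Put $J=O\otimes_\Lambda I_\Lambda$, and let $J_0$ be the submodule generated by $\partial H$. The quotient $J/J_0=O\otimes_\Lambda C$ is finitely generated over the Noetherian ring $O[t^{\pm1}]$, so its $\varpi$-torsion has bounded exponent. It is also $\varpi$-divisible, since $C=I_\Lambda C$. Hence it is torsion free. It follows that $\kappa\otimes J_0\cong\kappa\otimes J=\kappa^g$. By Nakayama's lemma, the finitely generated module $J_0$ has $g$ generators. It has rank at least $g$, because the basis of $F$ is part of the basis of $\Phi$. So $J_0$ is free of rank $g$, and $J$ is torsion free.

Since $\operatorname{cd}E^m\leq2$, the group $H_2(\Lambda;O)$ embeds in $H_2(\Lambda;D_c)=0$. So $H_2(\Lambda;\kappa)$ embeds in the $\varpi$-torsion of $H_1(\Lambda;O)\subset J$, and it vanishes. Thus $H_2(\Lambda;\F_p)=0$. By Proposition \ref{factor}$(1)$, $H_2(E^m;\F_p)$ injects into this group.

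Finally, $\partial H$ spans a $g$-dimensional subspace of $D_c\otimes I_{E^m}\cong D_c\otimes I_\Lambda$ for all large $c$. As $E^m$ is finitely presented, (D2) gives the same conclusion over $D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{crit}]
Let $G^m$ be the saturation of $H$ in $E^m$. By Propositions \ref{factor} and \ref{exhaust}, it is finitely generated, $b(G^m)=g$, and $H_2(G^m;\F_2)=0$. Since $\chi(G^m)=1-g$, we get $G^m\in\cP$. Proposition \ref{least} now provides $E_*$ and $N$, with $E_*\leq G^m\leq\Lambda$ for every $m$.

The automorphism $\theta$ preserves $\cP$, so it preserves $E_*$. As $N$ is aspherical, $\varphi$ extends to a homotopy equivalence of $N$. By Waldhausen's theorem \cite[Theorem 13.6]{hempel}, this is homotopic relative to the boundary to a homeomorphism, which we may smooth. This proves $(1)$.

For $(2)$, note that $H_2(E^m)=0$ and that $H_1(E^m)$ is free abelian, with $H_1(F)$ as a summand. Choose elements $y_i\in E^m$ completing a basis of $H_1(E^m)$. By Stallings' theorem, $F*F(y_i)\to E^m$ is an isomorphism on all lower central quotients. Killing the $y_i$ therefore defines a homomorphism $r\colon E^m\to\Fh$ that is the identity on $F$. It is then the identity on $G^m$, because $F$ surjects onto every finite $2$-group quotient of $G^m$. So $r(E^m)$ contains $H$. Its first homology is generated by $F$, so $r(E^m)\in\cP$.

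By Proposition \ref{extend}, $\rho$ extends from $E_*$ to $r(E^m)$. Composing with $r$ extends it to $E^m$. The spaces of extensions to the $E^m$ are thus nonempty and compact, so their inverse limit is nonempty. We obtain an extension of $\rho$ to $\Lambda$, and $\sigma$ is its composition with the surjection $\Gamma\to\Lambda$.
\end{proof}

\section{From Knots to Links}

Part of Theorem \ref{knots} carries over to links. Following \cite{mcdonald}, call a link \textbf{weakly doubly slice} if it is a transverse cross section of an unknotted 2-sphere. We orient it as the boundary of one half of that sphere. For a fibered link, the closed monodromy is obtained by capping off every boundary component of the fiber.

\begin{Prop}
\label{links}
If a fibered oriented link whose fiber has genus at least two is topologically weakly doubly slice, then its closed monodromy extends over $S^3$.
\end{Prop}

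\begin{proof}
The generator of the first cohomology of the sphere exterior restricts to the class of the fibration. Surgery on the sphere attaches $B^3\times S^1$ to this exterior. The components of the link, viewed as circles in $\partial B^3$, bound disjoint discs in $B^3$. The products of these discs with $S^1$ fill the link exterior along the slopes on which the fibration class vanishes. This embeds $M_\varphi$ in $S^1\times S^3$ as in Theorem \ref{mainthm}.
\end{proof}

Our construction gives a smooth weak double slicing when the fiber embeds properly in $B^3$ so that the monodromy extends by the identity on $\partial B^3$. Proposition \ref{links} falls short of this, because the closed monodromy forgets how the capping discs are braided. We expect the conclusion to survive.

\begin{Conj}
A fibered link that is topologically weakly doubly slice is smoothly weakly doubly slice.
\end{Conj}

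For knots, we do not know whether the surface in part $(3)$ of Theorem \ref{knots} can always be taken to be a Heegaard surface; compare \cite{fk} in genus two. If it can, then the doubly slice fibered knots are exactly those whose closed monodromies are conjugate into a Goeritz group of $S^3$.

\begin{thebibliography}{99}

\bibitem{agol}
Ian Agol.
\newblock Criteria for virtual fibering.
\newblock {\em J. Topol.}, 1:269--284, 2008.

\bibitem{as}
Iain Aitchison and Daniel Silver.
\newblock On certain fibred ribbon disc pairs.
\newblock {\em Trans. Amer. Math. Soc.}, 306:529--551, 1988.

\bibitem{bf}
Mladen Bestvina and Mark Feighn.
\newblock A combination theorem for negatively curved groups.
\newblock {\em J. Differential Geom.}, 35:85--101, 1992. Addendum, 43:783--788, 1996.

\bibitem{cg}
Andrew Casson and Cameron Gordon.
\newblock A loop theorem for duality spaces and fibred ribbon knots.
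\newblock {\em Invent. Math.}, 74:119--137, 1983.

\bibitem{cerf}
Jean Cerf.
\newblock {\em Sur les diff\'eomorphismes de la sph\`ere de dimension trois $(\Gamma_4=0)$}.
\newblock Lecture Notes in Math. 53, Springer, 1968.

\bibitem{dd}
Warren Dicks and Martin Dunwoody.
\newblock {\em Groups acting on graphs}.
\newblock Cambridge University Press, 1989.

\bibitem{donald}
Andrew Donald.
\newblock Embedding {S}eifert manifolds in {$S^4$}.
\newblock {\em Trans. Amer. Math. Soc.}, 367:559--595, 2015.

\bibitem{el}
Beno Eckmann and Peter Linnell.
\newblock Poincar\'e duality groups of dimension two, II.
\newblock {\em Comment. Math. Helv.}, 58:111--114, 1983.

\bibitem{fisher}
Sam Fisher.
\newblock On the cohomological dimension of kernels of maps to $\Z$.
\newblock arXiv:2403.18758.

\bibitem{fls}
Sam Fisher, Marco Linton, and Pablo S\'anchez-Peralta.
\newblock Coherent RFRS groups.
\newblock arXiv:2603.16763.

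\bibitem{fox}
Ralph Fox.
\newblock Some problems in knot theory.
\newblock In {\em Topology of 3-manifolds and related topics}, pages 168--176. Prentice-Hall, 1962.

\bibitem{fq}
Michael Freedman and Frank Quinn.
\newblock {\em Topology of 4-manifolds}.
\newblock Princeton University Press, 1990.

\bibitem{fk}
Kenta Funayoshi and Yuya Koda.
\newblock Extending automorphisms of the genus-2 surface over the 3-sphere.
\newblock arXiv:1803.05116.

\bibitem{gr}
Murray Gerstenhaber and Oscar Rothaus.
\newblock The solution of sets of equations in groups.
\newblock {\em Proc. Nat. Acad. Sci. U.S.A.}, 48:1531--1533, 1962.

\bibitem{gordon}
Cameron Gordon.
\newblock Ribbon concordance of knots in the 3-sphere.
\newblock {\em Math. Ann.}, 257:157--170, 1981.

\bibitem{hempel}
John Hempel.
\newblock {\em 3-Manifolds}.
\newblock Ann. of Math. Studies 86, Princeton University Press, 1976.

\bibitem{hempelrf}
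John Hempel.
\newblock Residual finiteness for 3-manifolds.
\newblock In {\em Combinatorial group theory and topology}, Ann. of Math. Studies 111, pages 379--396, 1987.

\bibitem{hk}
Jonathan Hillman and Dessislava Kochloukova.
\newblock Finiteness conditions and $PD_r$-group covers of $PD_n$-complexes.
\newblock {\em Math. Z.}, 256:45--56, 2007.

\bibitem{issamccoy}
Ahmad Issa and Duncan McCoy.
\newblock Smoothly embedding {S}eifert fibered spaces in {$S^4$}.
\newblock arXiv:1810.04770.

\bibitem{jaikin}
Andrei Jaikin-Zapirain.
\newblock Free groups are $L^2$-subgroup rigid.
\newblock Preprint, 2024.

\bibitem{kielak}
Dawid Kielak.
\newblock Residually finite rationally solvable groups and virtual fibring.
\newblock {\em J. Amer. Math. Soc.}, 33:451--486, 2020.

\bibitem{luck}
Wolfgang L\"uck.
\newblock Approximating $L^2$-invariants by their finite-dimensional analogues.
\newblock {\em Geom. Funct. Anal.}, 4:455--481, 1994.

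\bibitem{mcdonald}
Clayton McDonald.
\newblock Doubly slice odd pretzel knots.
\newblock arXiv:1904.12955.

\bibitem{slices}
Clayton McDonald.
\newblock Surface slices and homology spheres.
\newblock Preprint, 2022.

\bibitem{meier}
Jeffrey Meier.
\newblock Distinguishing topologically and smoothly doubly slice knots.
\newblock {\em J. Topol.}, 8:315--351, 2015.

\bibitem{os}
Boris Okun and Kevin Schreve.
\newblock Orders and fibering.
\newblock arXiv:2403.16102.

\bibitem{pt}
Jesse Peterson and Andreas Thom.
\newblock Group cocycles and the ring of affiliated operators.
\newblock {\em Invent. Math.}, 185:561--592, 2011.

\bibitem{quillen}
Daniel Quillen.
\newblock On the associated graded ring of a group ring.
\newblock {\em J. Algebra}, 10:411--418, 1968.

\bibitem{schick}
Thomas Schick.
\newblock $L^2$-determinant class and approximation of $L^2$-Betti numbers.
\newblock {\em Trans. Amer. Math. Soc.}, 353:3247--3265, 2001.

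\bibitem{sikorav}
Jean-Claude Sikorav.
\newblock {\em Homologie de Novikov associ\'ee \`a une classe de cohomologie r\'eelle de degr\'e un}.
\newblock Th\`ese, Orsay, 1987.

\bibitem{stallings}
John Stallings.
\newblock Homology and central series of groups.
\newblock {\em J. Algebra}, 2:170--181, 1965.

\bibitem{swarup}
G.~Ananda Swarup.
\newblock Relative version of a theorem of Stallings.
\newblock {\em J. Pure Appl. Algebra}, 11:75--82, 1977.

\bibitem{wall}
C.~T.~C. Wall.
\newblock Poincar\'e complexes, I.
\newblock {\em Ann. of Math.}, 86:213--245, 1967.

\bibitem{zeeman}
E.~Christopher Zeeman.
\newblock Twisting spun knots.
\newblock {\em Trans. Amer. Math. Soc.}, 115:471--495, 1965.

\bibitem{zimmermann}
Bruno Zimmermann.
\newblock Das Nielsensche Realisierungsproblem f\"ur hinreichend gro{\ss}e 3-Mannigfaltigkeiten.
\newblock {\em Math. Z.}, 180:349--359, 1982.

\bibitem{pronil}
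Pronilpotent completions of groups and concordance theory.
\newblock Preprint, arXiv:2612.34007, 2026.

\bibitem{parafree}
The Strong Parafree Conjecture and the Baumslag--Mikhailov Problem.
\newblock Preprint, arXiv:2612.22867, 2026.

\end{thebibliography}

\end{document}
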